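\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\eps{\epsilon}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\cO{\mathcal{O}}
\newcommand\cM{\mathcal{M}}

\title{On the Lehmer Conjecture for Polynomials over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the dynamical Lehmer conjecture, with the optimal exponent and no logarithmic loss, for polynomials of any degree $D\geq 3$ over a complex function field that are in general position at their poles.
\end{abstract}

Let $K$ be the function field of a smooth projective complex curve, and let
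$$f(z)=z^D+a_1z^{D-1}+\dots+a_D\in K[z],\qquad D\geq 3.$$
We write $f^n$ for the $n$-th iterate of $f$. Suppose that $\alpha$ is algebraic of degree $d$ over $K$. For each place $v$ of $K$, let $\alpha_1,\dots,\alpha_d$ be its conjugates in $\overline{K_v}$. The (logarithmic) Mahler measure of $\alpha$ relative to $f$ is
$$m_f(\alpha)=\sum_v\sum_{i=1}^d\ \lim_{n\to\infty}D^{-n}\max\{0,-\operatorname{ord}_v f^n(\alpha_i)\}.$$
It equals $d\,\hat h_f(\alpha)$, where $\hat h_f$ is the canonical height of Call and Silverman \cite{CS}.

With $\Q$ in place of $K$ and $f(z)=z^D$, the same recipe gives the logarithm of the classical Mahler measure. The Lehmer conjecture asserts that its positive values stay away from $0$. Breuillard and Varj\'u showed this to be equivalent to uniform exponential growth of the set of values at $\alpha$ of polynomials with coefficients in $\{0,1\}$ \cite{BV1}, and also to a counting statement modulo almost all primes \cite{BV2}. The best general lower bound is still Dobrowolski's \cite{Do}, of order $(\log\log d/\log d)^3$.

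The dynamical Lehmer conjecture \cite[Conjecture 3.25]{Si} predicts the same gap for an arbitrary map, that is, $\hat h_f(\alpha)\geq c/d$ unless $\alpha$ is preperiodic. Over number fields, weaker bounds are known for special polynomials. See Habegger and Schmidt \cite{HS}, who build on Dimitrov's proof of the Schinzel--Zassenhaus conjecture \cite{Di}, and Mello \cite{Me}. For elliptic curves, including those over function fields, see Hindry and Silverman \cite{HiS}.

In this note we prove the function field form of the conjecture for polynomials in general position. To say what this means, put
$$r_v=\max_i\frac{-\operatorname{ord}_v a_i}{i},\qquad \Sigma=\{v: r_v>0\}.$$
Thus $\Sigma$ is the set of poles of $f$. For $v\in\Sigma$ choose $s\in\overline{K_v}$ with $\operatorname{ord}_v s=-r_v$. Then $s^{-D}f(sY)$ reduces to a monic polynomial $g_v\in\C[Y]$ of degree $D$. Its roots $y_1,\dots,y_D$ are well defined up to a common factor. Let $W_v$ be the $\Q$-span of their differences. We say that $f$ is \emph{in general position} if
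\begin{enumerate}
\item[$(G1)$] $\dim_\Q W_v=D-1$ for every $v\in\Sigma$, and
\item[$(G2)$] for at least one $v\in\Sigma$, every $c\in\C$ with $cW_v\subset W_v$ is rational.
\end{enumerate}

\begin{theorem}\label{main}
Let $f$ be in general position. Then there is $c_f>0$ such that every $\alpha\in\overline K$ that is not preperiodic satisfies $m_f(\alpha)\geq c_f$. Equivalently,
$$\hat h_f(\alpha)\geq \frac{c_f}{[K(\alpha):K]}.$$
\end{theorem}

One may think of $f$ as a curve in the weighted projective compactification of the space of monic polynomials. The hypothesis concerns only the points $g_v$ where this curve meets the boundary. It holds as soon as $\Sigma\neq\emptyset$ and the roots of each $g_v$ are affinely independent over $\overline\Q$, so only countably many proper subvarieties of the boundary have to be avoided. It is also easy to check in concrete cases.

\begin{corollary}\label{galois}
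Let $K=\C(t)$ and $e\geq1$, and suppose that $a_i\in\C[t]$ has degree at most $ei$ for each $i$. Let $b_i$ be the coefficient of $t^{ei}$ in $a_i$. Suppose that $g(Y)=Y^D+b_1Y^{D-1}+\dots+b_D$ has Galois group $S_D$ over $\Q(b_1,\dots,b_D)$. If $D=3$, suppose also that $g$ is not of the form $(Y-a)^3-b$. Then the conclusion of Theorem \ref{main} holds.
\end{corollary}

By Hilbert's irreducibility theorem, for each $D$ and $e$ this covers a set of density one among such $f$ with integer coefficients. By \cite{Os}, it covers $z^D-t^{D-1}z-t^D$ for every $D\geq3$.

\begin{corollary}\label{factors}
Let $f$ be in general position and let $\beta\in K$ be non-preperiodic. Then for every $n$, the polynomial $f^n(z)-\beta$ has at most $\hat h_f(\beta)/c_f$ irreducible factors over $K$, counted with multiplicity.
\end{corollary}

The roots of these factors have unbounded degree and Mahler measure at most $\hat h_f(\beta)$. So the dependence on the degree in Theorem \ref{main} is best possible.

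We should be clear about what is not proved. The classical Lehmer conjecture remains open, and our argument does not bear on it directly. Nor do we treat polynomials over $K$ that fail $(G1)$ or $(G2)$. The constant $c_f$ comes from a compactness argument and is not explicit.

The proof uses neither auxiliary polynomials nor Frobenius congruences. We view the conjugates of $\alpha$ as a measure with rational masses and look at its first non-zero moment. Examining the first non-zero coefficient of an integral power series is an old device in this subject, used for instance by Smyth \cite{Sm}. Here we exploit the fact that, at a place of $K$, a rational mass is either zero or a unit. If $m_f(\alpha)$ is small, this leaves very few possibilities for the first non-zero moment. We show that each of them can be cancelled by a measure living on the Julia sets. Repeating this forever is impossible if some conjugate of $\alpha$ lies off a Julia set. The tools we borrow are the calculus of slopes on the tree of discs \cite{BR}, the minimum distance of Reed--Muller codes, and the Mittag-Leffler argument for inverse limits.

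We first reduce Theorem \ref{main} to the cancellation step, which is Proposition \ref{cancel}. We then prove that proposition, and finally deduce the corollaries.

\section{Proof that Proposition \ref{cancel} implies Theorem \ref{main}}

For $v\in\Sigma$, let $\Omega_v$ be a complete algebraically closed extension of $K_v$ with value group $\R$. On $\Omega_v$ we use the \emph{degree} $\deg_v=-\operatorname{ord}_v/r_v$, so that $\deg_v s=1$. We often drop the index $v$. Let $\cO$ be the ring of functions in $K$ that are regular outside $\Sigma$. We will often use the following form of the product formula:
\begin{equation}\label{product}
\text{if }c\in\cO\setminus\{0\},\text{ then }\max_{v\in\Sigma}\deg_v c\geq0,\text{ with equality only if }c\in\C.
\end{equation}

Fix $v\in\Sigma$. We call $\rho$ the \emph{radius} of the disc $\{\deg(z-a)\leq\rho\}$, and we put $\Delta_0=\{\deg z\leq1\}$. By $(G1)$ the $y_l$ are distinct. Hence $f$ has roots $\xi_1,\dots,\xi_D$ such that $\xi_l/s$ reduces to $y_l$. By Hensel's lemma, $f$ maps each open disc $\{\deg(z-\xi_l)<1\}$ bijectively onto $\{\deg z<D\}$, and adds $D-1$ to the degree of every difference. Off these discs, $\deg f(z)=D\max\{1,\deg z\}$.

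It follows that $f^{-j}(\Delta_0)$ is a disjoint union of $D^j$ closed discs of radius $1-j(D-1)$. We call them the \emph{cells of level $j$}. Each has an address $(l_0,\dots,l_{j-1})$, where $\xi_{l_i}$ is the root nearest to its image under $f^i$. Each contains $D$ cells of the next level, its \emph{children}. Put
$$J_v=\bigcap_j f^{-j}(\Delta_0),\qquad G_v(z)=\lim_{n\to\infty}D^{-n}\max\{0,\deg f^n(z)\}.$$
The Julia set $J_v$ is a Cantor set, and it is the zero set of $G_v$.

By a \emph{measure} on $J_v$ we mean a finitely additive $\Q$-valued function on its clopen subsets. Rational numbers have degree at most $0$, so continuous $\Omega_v$-valued functions can be integrated by Riemann sums. The degree of an integral is at most the supremum of the degree of the integrand.

A \emph{charge} is a family $\nu=(\nu_v)_{v\in\Sigma}$ with the following two properties.
\begin{itemize}
\item Each $\nu_v$ is the sum of a measure on $J_v$ and finitely many non-zero rational point masses at points of $\Omega_v\setminus J_v$. We call these points the \emph{outer points}.
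\item For each $j\geq0$ there is $p_j\in\cO$ such that $\int z^j\,d\nu_v=p_j$ for all $v\in\Sigma$.
\end{itemize}
The \emph{order} of $\nu$ is the least $j$ with $p_j\neq0$. Its \emph{cost} is $\max_v\sum_b G_v(b)$, where $b$ runs over the outer points of $\nu_v$. Charges form a $\Q$-vector space. The roots of a monic $P\in\cO[z]$, counted with multiplicity, form a charge $[P]$.

A charge can be pulled back by $f^I$, giving each preimage of a point the mass of that point. The sum of $z^j$ over the roots of $f^I(z)=X$ is a polynomial in $\cO[X]$ of degree at most $j/D^I$. When $j=mD^I$ its leading term is $D^IX^m$. So if $\nu$ has order $m$, its pull-back is a charge of order $mD^I$, with first non-zero moment $D^Ip_m$.

\begin{proposition}\label{cancel}
Let $f$ be in general position. There is $\eps_0>0$ such that for every charge $\nu$ of cost at most $\eps_0$ and finite order $k\geq D$, there is a charge $\nu'$ without outer points such that $\nu-\nu'$ has order greater than $k$.
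\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
The fixed points of $f$ have multipliers of degree $D-1$ at each $v\in\Sigma$, so $f$ is not isotrivial. For non-isotrivial polynomials over a function field, the points of canonical height zero are preperiodic \cite{Be}. Hence $m_f(\alpha)>0$.

Let $P$ be the monic minimal polynomial of $\alpha$, of degree $d$. If a coefficient of $P$ has a pole at some $v\notin\Sigma$, then $v$ contributes at least $1$ to $m_f(\alpha)$, by the Gauss lemma. So assume that $P\in\cO[z]$.

The charge $[P]-\frac dD[f(z)-z]$ has $p_0=0$. Its pull-back $\nu$ by $f$ therefore has order at least $D$. Since $r_v\geq1/D$ and $G_v\circ f=DG_v$, the cost of $\nu$ is at most $D\,m_f(\alpha)$. Since $m_f(\alpha)>0$, some $\nu_v$ has an outer point $b$.

Choose $n$ with $\deg f^n(b)>1$, and let
$$Q(z)=f^n(z)^N\prod_{b'\neq b}(z-b'),$$
where $b'$ runs over the other outer points of $\nu_v$. If $N$ is large, then $\deg Q(b)>\sup_{J_v}\deg Q$. So $Q$ has non-zero integral against every charge with the same outer part as $\nu$. The orders of all such charges are therefore bounded.

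If $D\,m_f(\alpha)\leq\eps_0$, repeated use of Proposition \ref{cancel} contradicts this bound. Hence we may take $c_f=\min\{1,\eps_0/D\}$.
\end{proof}

\section{Proof of the local estimates}

In this section $\nu$ is a charge of cost $\eps<D^{-7}$ and finite order $k$, and $I\geq1$ is an integer such that
\begin{equation}\label{level}
k\geq (D-\tfrac12)D^{I-1}.
\end{equation}
Put $F=-\sum_{j\geq1}p_jz^{-j}/j\in\cO[[1/z]]$. At a place $v\in\Sigma$, the derivative of $F$ is the expansion at infinity of
$$\Gamma(z)=\int\frac{d\nu_v(a)}{z-a}.$$

Write $0\leq n<D^I$ in base $D$ as $n=\sum n_jD^j$. Put $\sigma(n)=\sum n_j$ and $Z_n=\prod_j(f^j)^{n_j}$. Then $Z_n$ is monic of degree $n$. We call a rational function $R$ \emph{admissible} if it is a finite, possibly empty, sum of terms
\begin{equation}\label{term}
\frac{c\,Z_n}{(f^I)^e},\qquad e\geq1,\quad c\in\cO\setminus\{0\},\quad \deg_vc+\sigma(n)\leq e\ \text{ for all }v\in\Sigma.
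\end{equation}
By \eqref{product}, each such term has $\sigma(n)\leq e$. We are going to approximate $F$ by admissible functions.

\bigskip

Fix $v\in\Sigma$. Let $T$ be the tree of closed discs that meet $J_v$, with distance measured by the change of radius. It consists of a ray above $\Delta_0$, together with edges of length $D-1$ joining each cell to its children. Define $G$ on $T$ to be the radius on the ray, $D^{-j}$ at the cells of level $j$, and affine on each edge. It has slope $D^{-j}$ on an edge whose lower end has level $j$.

We say that an outer point is \emph{attached} to the smallest $x\in T$ that contains it. The value of $G_v$ at the point is then $G(x)$. Let $b(x)$ be the number of outer points attached to $x$, so that $\sum_x b(x)G(x)\leq\eps$.

Let $x=\{\deg(z-a)\leq\rho(x)\}$. Write $z=a+\tau Y$ with $\deg\tau=\rho(x)$. For a rational function $h$, let $\deg_xh$ be the degree given by the Gauss norm in $Y$. We recall some standard facts (see \cite{BR}). The function $x\mapsto\deg_xh$ is continuous and piecewise affine, and $\deg_x(dh/dY)\leq\deg_xh$. Suppose that $\deg_xh=0$, and let $\tilde h(Y)$ be the reduction of $h$. Then:
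\begin{itemize}
\item The order of $\tilde h$ at a point is the number of zeros minus the number of poles of $h$ in the corresponding residue class.
\item This order is the rate at which $\deg_x h$ falls as $x$ moves into that class. The order at $\infty$ plays the same role for the upward direction.
\item The sum of the residues of $h\,dY$ in a class has degree at most $0$, and it reduces to the residue of $\tilde h\,dY$.
\end{itemize}

Let $R\neq F$ be admissible, and define
$$w(x)=-\deg_x(\Gamma-R')-\rho(x),\qquad u(x)=\min_{x'\supseteq x}w(x').$$
We consider these functions on $\{G\geq D^{-I}\}$, or on all of $T$ if $R=0$. We write $u_0$ for $u$ in the case $R=0$. If $F-R=cz^{-k'}+\dots$ with $c\neq0$, then $u=w=k'G-\deg c$ high up on the ray. The Riemann sums of $\Gamma$ converge uniformly on compact parts of $T$, and there $u$ is bounded above. So when we study $u$ locally, we may treat $\Gamma$ as a rational function with simple poles and rational residues.

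Clearly $\deg_x\Gamma+\rho(x)\leq0$. If $G(x)\geq D^{-I}$, the term \eqref{term} has degree at $x$ at most
$$\deg c+\sum_j n_j\max\{1,D^jG(x)\}-eD^IG(x).$$
This is at most $0$ when $G(x)=D^{-I}$, and it is strictly decreasing in $G(x)$. Therefore $u\geq0$. Moreover $\deg_xR'+\rho(x)<0$ whenever $G(x)>D^{-I}$, so in that region $u$ and $u_0$ have the same zero set.

The function $u$ is non-increasing as we descend $T$, and its slopes are integers. The \emph{inflow} $\kappa(x)\geq0$ is its rate of decrease just above $x$. The \emph{outflows} at $x$ are its rates of decrease in the directions of $T$ just below $x$. Let $S$ be the set of cells that are maximal elements of $\{u_0=0\}$. These cells are pairwise disjoint.

\bigskip

\noindent\emph{Claim 1.} Let $x\in T$, with $G(x)>D^{-I}$ if $R\neq0$. Then the inflow at $x$ exceeds the sum of the outflows by at most $b(x)+(D-1)1_S(x)$.

\begin{proof}
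We may assume that $\kappa=\kappa(x)>0$. Then $u=w$ at $x$ and just above it. Let $h$ be a constant multiple of $\tau(\Gamma-R')$ with $\deg_xh=0$. The constant has degree $w(x)$. The reduction $\tilde h$ vanishes to order $\kappa+1$ at $\infty$.

Suppose that $w(x)>0$. The sum of the residues of $(\Gamma-R')dz$ in a residue class is the mass of that class. It is rational and has degree at most $-w(x)$, so it is zero. Hence $\tilde h\,dY$ has no residues. As the residue characteristic is $0$, we have $\tilde h=H'$, where $H$ is a rational function vanishing to order $\kappa$ at $\infty$. So $H$ has at least $\kappa$ poles, counted with multiplicity. A pole of order $m$ in a direction of $T$ gives an outflow $m$. In any other class, the order of the pole is at most the number of outer points in the class. So the loss is at most $b(x)$.

Suppose that $w(x)=0$. Then we may take
\begin{equation}\label{log}
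\tilde h=\sum_{y}\frac{q_y}{Y-y},
\end{equation}
where $q_y\in\Q$ is the mass of the class $y$. This function has at least $\kappa+1$ poles. Hence $\kappa\leq b(x)$ if $x$ is not a cell. If $x$ is a cell, then $x\in S$ and $\kappa\leq b(x)+D-1$.
\end{proof}

Put $\theta_j=1-D^{j-I}$, and note that $\theta_{j+1}+D-1=D\theta_j$. Suppose that $\lambda:T\to\Z_{\geq0}$ bounds the loss of flow at every point with $G>D^{-I}$. Then every cell $\Delta$ of level $j\leq I$ satisfies
\begin{equation}\label{average}
u(\Delta)\geq\theta_j\,\kappa(\Delta)-D^j\sum_{x\subseteq\Delta}\lambda(x)G(x).
\end{equation}
Indeed, let $\Phi(t)$ be the total inflow at the points $x\subseteq\Delta$ with $G(x)=t$. Then $u(\Delta)$ exceeds the mean of $u$ over the cells of level $I$ in $\Delta$ by $D^j\int_{D^{-I}}^{D^{-j}}\Phi(t)\,dt$. That mean is non-negative, and $\Phi(t)\geq\kappa(\Delta)-\sum_{x\subseteq\Delta,\,G(x)>t}\lambda(x)$.

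Put $\eta=D^{-3}$. Given a weight $\lambda:T\to\Z_{\geq0}$ with $\sum\lambda G<1$, we call a cell \emph{$\lambda$-clean} if every cell $\Delta$ containing it, itself included, satisfies
$$\sum_{x\subseteq\Delta}\lambda(x)G(x)\leq\eta\,G(\Delta).$$
Such a weight vanishes on the ray. It also vanishes at each clean cell and on the edges from that cell to its children. The maximal cells violating the inequality are disjoint. Hence any disjoint family of cells that are not clean satisfies
\begin{equation}\label{maximal}
\sum G(\Delta)\leq\eta^{-1}\sum_x\lambda(x)G(x).
\end{equation}

Let $S_I$ be the set of cells in $S$ of level less than $I$.

\bigskip

\noindent\emph{Claim 2.} The weight $\lambda=b+(D-1)1_{S_I}$ satisfies $\sum\lambda G\leq D^4\eps$.

\begin{proof}
Take $R=0$. In this case \eqref{average} holds for the weight $b+(D-1)1_S$ with any level in place of $I$, and we let that level tend to infinity. The cells of $S$ are disjoint, so every $b$-clean cell satisfies
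$$\kappa(\Delta)\leq u_0(\Delta)+A,\qquad\text{where }A=D-1+\eta.$$
Let $\Delta'$ be a $b$-clean child of $\Delta$. No flow is lost on the edge between them, so
$$u_0(\Delta)+A\leq u_0(\Delta')+(D-1)\kappa(\Delta')+A\leq D\,(u_0(\Delta')+A).$$
Also $u_0(\Delta_0)+A\geq\kappa(\Delta_0)\geq k$. By \eqref{level}, a $b$-clean cell of level less than $I$ therefore has $u_0\geq D-\frac12-A>0$. So no cell of $S_I$ is $b$-clean, and \eqref{maximal} gives $\sum\lambda G\leq\eps+(D-1)D^3\eps$.
\end{proof}

From now on $\lambda$ is this weight, and \emph{clean} means $\lambda$-clean. By Claim 1, inequality \eqref{average} holds with this $\lambda$ for every admissible $R\neq F$. By \eqref{maximal}, the proportion of cells of level $I$ that are not clean is at most $D^7\eps$.

\bigskip

\noindent\emph{Claim 3.} Let $R$ be admissible, and suppose that $F-R=cz^{-k'}+\dots$ with $\deg_vc\geq0$. Write $k'=eD^I-n$ with $0\leq n<D^I$. If $\eps<D^{-2e-8}$, then there is a clean cell $\Delta$ of level $I$ such that
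$$\kappa(\Delta)\geq e\qquad\text{and}\qquad 0\leq u(\Delta)\leq e-\sigma(n)-\deg_vc.$$

\begin{proof}
We construct a random chain of cells $\Delta_0\supset\Delta_1\supset\dots\supset\Delta_I$. Put $k_0=k'$, and let $k_{j+1}$ be the outflow from $\Delta_j$ towards $\Delta_{j+1}$. If all outflows at $\Delta_j$ are at least $k_j/D$, we choose a child uniformly at random. Otherwise we take a child with the largest outflow, and call the step \emph{forced}. Once $2e+1$ forced steps have been made, all further choices are uniform.

Each cell of level $I$ is reached with probability at most $D^{2e+1-I}$. Since $D^{2e+1}D^7\eps<1$, some chain ends in a clean cell. Fix such a chain.

No flow is lost along it. Hence $\kappa(\Delta_j)\geq k_j$, the outflows at $\Delta_j$ add up to at least $k_j$ for $j<I$, and
\begin{equation}\label{drop}
u(\Delta_0)\leq k'-\deg c,\qquad u(\Delta_{j+1})\leq u(\Delta_j)-(D-1)k_{j+1}.
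\end{equation}
In particular, $Dk_{j+1}\geq k_j+1$ at a forced step.

Put $M_j=\theta_jk_j-u(\Delta_j)$. By \eqref{average} we have $M_j\leq\eta$. By \eqref{drop} we have
$$M_0\geq-e,\qquad M_{j+1}-M_j\geq\theta_j(Dk_{j+1}-k_j).$$
As $\theta_j\geq\frac12$ for $j<I$, making $2e+1$ forced steps would lead to $M_j\geq\frac12$. So there are fewer, and $k_{j+1}\geq k_j/D$ at every step. Thus
$$k_j\geq\lceil k'/D^j\rceil=eD^{I-j}-\lfloor n/D^j\rfloor.$$
In particular $\kappa(\Delta_I)\geq e$. Since $(D-1)\sum_{j\geq1}\lfloor n/D^j\rfloor=n-\sigma(n)$, we also get $(D-1)\sum_{j=1}^Ik_j\geq k'-e+\sigma(n)$. Now apply \eqref{drop}.
\end{proof}

For a cell $\Delta$ of level $I$, let $\Delta^+$ be the residue class of its parent that contains it. The map $f^I$ sends $\Delta^+$ bijectively onto $\{\deg X<D\}$. Let $\psi_\Delta$ be the inverse map.

Write an admissible function as $R=\sum_eA_e/(f^I)^e$, by grouping the terms \eqref{term} according to $e$. Let $\Theta_m(\Delta)$ be the residue of $(f^I)^m\,dR$ in $\Delta^+$. Changing variables, we find
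\begin{equation}\label{theta}
\Theta_m(\Delta)=-m\sum_{e\geq m}\big(\text{coefficient of }X^{e-m}\text{ in }A_e(\psi_\Delta(X))\big).
\end{equation}

\bigskip

\noindent\emph{Claim 4.} Let $E\geq1$ be an integer and suppose that $\eps<D^{-2E-8}$. Then there is an admissible $R$, all of whose terms have $e\leq E+1$, with the following properties for every $v\in\Sigma$ and $0\leq m\leq E$. First,
\begin{equation}\label{total}
\sum_{\Delta\text{ of level }I}\Theta_m(\Delta)=\int (f^I)^m\,d\nu_v.
\end{equation}
Second, every clean cell $\Delta$ of level $I$ satisfies
\begin{equation}\label{local}
\deg\Big(\Theta_m(\Delta)-\int_{\Delta^+}(f^I)^m\,d\nu_v\Big)\leq Dm-E.
\end{equation}

\begin{proof}
Start with $R=0$. Suppose that $F-R=cz^{-k'}+\dots$ with $c\neq0$ and $k'=eD^I-n\leq ED^I$. Then $c\in\cO$. By Claim 3, we have $\deg_vc+\sigma(n)\leq e$ at each $v$ with $\deg_vc\geq0$. Such a $v$ exists by \eqref{product}. Hence $\sigma(n)\leq e$, and the inequality holds at the remaining places of $\Sigma$ too. So we may add the term \eqref{term} to $R$, and this increases $k'$.

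After finitely many steps, $F-R$ vanishes at infinity to some order $k'>ED^I$. If $R=F$, we add $(f^I)^{-E-1}$ to $R$, so that $k'$ is finite. Now $(f^I)^m(\Gamma-R')=O(z^{-2})$, and \eqref{total} follows from the residue theorem.

Let $\Delta_0\supset\dots\supset\Delta_I=\Delta$ be the cells containing a clean cell $\Delta$. By \eqref{average}, $\theta_j\kappa(\Delta_j)\leq u(\Delta_j)+\eta$. For $1\leq j<I$ we deduce that
$$u(\Delta_{j-1})+\eta\leq u(\Delta_j)+\eta+(D-1)\kappa(\Delta_j)\leq\frac{D\theta_{j-1}}{\theta_j}\,(u(\Delta_j)+\eta).$$
So $D^j(u(\Delta_j)+\eta)/\theta_j$ is non-decreasing for $0\leq j<I$. At $j=0$ it is at least $\kappa(\Delta_0)\geq k'$. Therefore
$$w(\Delta_{I-1})\geq u(\Delta_{I-1})\geq E(D-1)-\eta\geq E.$$
The polynomial $f^I$ has degree $D$ at the point $\Delta_{I-1}$ of $T$. So the residues of $(f^I)^m(\Gamma-R')dz$ in the class $\Delta^+$ have a sum of degree at most $Dm-E$. This is \eqref{local}.
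\end{proof}

\section{Proof of Proposition \ref{cancel}}

We need two lemmas. The first is the dual form of the familiar bound for the minimum distance of Reed--Muller codes. Say that a function on $\{1,\dots,D\}^I$ has \emph{complexity at most $L$} if it is a sum of functions that each depend on at most $L$ coordinates.

\begin{lemma}\label{RM}
Let $U\subset\{1,\dots,D\}^I$ be a set whose complement has density less than $D^{-L}$. Then there are rational numbers $(\omega_l)_{l\in U}$ such that
$$\sum_{l}\phi(l)=\sum_{l\in U}\omega_l\,\phi(l)$$
for every $\phi$ of complexity at most $L$ with values in a $\Q$-vector space.
\end{lemma}

\begin{proof}
By linear algebra, it is enough to show that a non-zero $\Q$-valued $\phi$ of complexity at most $L$ cannot vanish on $U$. Expand $\phi$ in the basis of functions $\prod_{j\in V}1_{l_j=a_j}$, where all $a_j\neq D$. Only sets with $|V|\leq L$ occur. Take a maximal set $V$ that occurs. However we fix the coordinates outside $V$, the coefficients belonging to $V$ are unchanged, so the restricted function is non-zero. Thus $\phi\neq0$ on a set of density at least $D^{-L}$.
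\end{proof}

For $B\geq1$, let $\cM_B$ be the $\Q$-vector space of families $(\mu_v)_{v\in\Sigma}$ of measures on the sets $J_v$ with the following property: there are $q_0,\dots,q_B\in\cO$ such that
$$\deg_v\Big(\int z^m\,d\mu_v-q_m\Big)\leq-B\qquad(v\in\Sigma,\ 0\leq m\leq B).$$
The $q_m$ are unique by \eqref{product}. We note that
\begin{equation}\label{osc}
\deg(z^m-z'^m)\leq m-N\qquad\text{if $z$ and $z'$ lie in the same cell of level $N$.}
\end{equation}

\begin{lemma}\label{ML}
There is $B\geq D$, depending only on $f$, such that for every element of $\cM_B$ there is a charge without outer points whose first $D$ moments are $q_0,\dots,q_{D-1}$.
\end{lemma}

\begin{proof}
Let $\pi_N$ be the map that records the masses of the cells of level $N$ at all $v\in\Sigma$. The spaces $\pi_N(\cM_B)$ are finite dimensional and decrease with $B$, so they stabilise at some space $V_N$. The natural maps $V_{N+1}\to V_N$ are onto. Choose $B\geq D$ with $\pi_D(\cM_B)=V_D$.

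Given $\mu\in\cM_B$, lift $\pi_D(\mu)$ successively to $V_{D+1},V_{D+2},\dots$. This defines a family of measures $\mu'$. For all $N$ and $B'$, it agrees on the cells of level $N$ with an element of $\cM_{B'}$. By \eqref{osc}, each moment of $\mu'$ lies in the closure of $\cO$ in $\prod_{v\in\Sigma}\Omega_v$. By \eqref{product}, $\cO$ is discrete and closed there. So $\mu'$ is a charge.

Finally, $\pi_D(\mu')=\pi_D(\mu)$. For $m<D$, the $m$-th moment of $\mu'$ therefore differs from $q_m$ by an element of $\cO$ of negative degree at all $v\in\Sigma$. That element is zero.
\end{proof}

Now let $\nu$ be a charge of finite order $k\geq D$ and cost $\eps$, and write $F=cz^{-k}+\dots$. We assume that $\eps$ is small enough in terms of $D$ and the constant $B$ of Lemma \ref{ML}. The next three claims prove the proposition.

\bigskip

\noindent\emph{Claim 5.} Either $k=mD^I$ with $1\leq m\leq D-1$ and $I\geq1$, or $k=D^I-D^j$ with $0\leq j\leq I-2$.

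\begin{proof}
Choose $I\geq1$ with $D^I\leq k<D^{I+1}$, and write $k=eD^I-n$ with $0\leq n<D^I$. If $n=0$ we are in the first case. So assume that $n\neq0$. Then $2\leq e\leq D$.

Choose $v$ with $\deg_vc\geq0$, and apply Claim 3 with $R=0$. We obtain a clean cell $\Delta$ of level $I$ with $\kappa(\Delta)\geq2$ and $u_0(\Delta)\leq e-\sigma(n)$. No outer point is attached to $\Delta$ or to the edges leading to its children.

Suppose that $u_0(\Delta)=0$. In a suitable coordinate, the residue classes of the children of $\Delta$ are $y_1,\dots,y_D$. So the non-zero function \eqref{log} has the form $\sum_lq_l/(Y-y_l)$ with $q_l\in\Q$. It vanishes to order at least $3$ at $\infty$, so $\sum q_l=\sum q_ly_l=0$. This contradicts $(G1)$.

Hence $u_0(\Delta)>0$. By Claim 1, some outflow at $\Delta$ is at least $1$, and this flow persists along the whole edge. Since $u_0\geq0$, it follows that $u_0(\Delta)\geq D-1$. Thus $e=D$ and $\sigma(n)=1$. This is the second case, with $I+1$ in place of $I$.
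\end{proof}

\noindent\emph{Claim 6.} The proposition holds if $k=D^I-D^j$ with $0\leq j\leq I-2$.

\begin{proof}
We first show that $c$ is rational. Condition \eqref{level} holds, so we can apply Claim 4 with $E=D$. We work at a place $v$ that satisfies $(G2)$. By \eqref{term} and \eqref{product},
$$A_1=c_*+\sum_{i<I}c_if^i,\qquad\text{where }c_i\in\C\text{ and }\deg c_*\leq1.$$
Comparing the leading terms of $F$ and $R$ gives $c_j=c$.

Let $\Delta$ be a clean cell with address $(l_0,\dots,l_{I-1})$. On $\Delta_0$, the function $f^i\circ\psi_\Delta-\xi_{l_i}$ has degree at most $2-D<1$. So if we replace each $f^i\circ\psi_\Delta$ by the constant $\xi_{l_i}$, then $A_e\circ\psi_\Delta$ changes by a function of degree less than $e$ on $\Delta_0$. Its coefficient of $X^{e-1}$ changes by an element of degree less than $1$. By \eqref{theta}, $-\Theta_1(\Delta)/s$ therefore reduces to $\tilde c_*+\sum_ic_iy_{l_i}$, where $\tilde c_*$ is the reduction of $c_*/s$.

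On the other hand, the part of $\nu_v$ in $\Delta^+$ is carried by the children of $\Delta$. Let $q_1,\dots,q_D\in\Q$ be their masses. By \eqref{local} with $m=0$, we have $\sum q_l=0$. By \eqref{local} with $m=1$, the element $\Theta_1(\Delta)/s$ reduces to $\sum q_ly_l$. Therefore
$$\tilde c_*+\sum_{i<I}c_iy_{l_i}\in W_v$$
for every clean address.

The proportion of addresses that are not clean is less than $1/D$. So there are $D$ clean addresses that differ only in the coordinate $l_j$. Subtracting the corresponding relations gives $cW_v\subset W_v$. Hence $c\in\Q$.

Now consider the charge
$$\mu=[f^I-f^j]-\tfrac1D\,[f^{I+1}-f^I].$$
It has total mass zero. It is carried by preperiodic points, so it has no outer points. Its series $F$ is
$$\log\Big(1-\frac{f^j}{f^I}\Big)-\frac1D\log\frac{f^{I+1}-f^I}{(f^I)^D}=-z^{-k}+\dots.$$
So we may take $\nu'=-c\mu$.
\end{proof}

\noindent\emph{Claim 7.} The proposition holds if $k=m_0D^I$ with $1\leq m_0\leq D-1$ and $I\geq1$.

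\begin{proof}
Put $q_m=\int(f^I)^m\,d\nu_v$. This is an element of $\cO$ that does not depend on $v$. We have $q_m=0$ for $m<m_0$, and $q_{m_0}=p_k$. We will show that $q_0,\dots,q_B$ are the approximate moments of an element of $\cM_B$.

Apply Claim 4 with $E=(D+1)B$, and put $N=2B$. Fix $v\in\Sigma$, and let $0\leq m\leq B$. We regard $\Theta_m$ as a function of the address $(l_0,\dots,l_{I-1})$.

If $I-i\leq N$, then $f^i\circ\psi_\Delta$ depends on at most $N$ coordinates of the address. If $I-i>N$, it maps $\Delta_0$ into the cell with address $(l_i,\dots,l_{i+N-1})$, and we replace it by a point of that cell, chosen once and for all. By \eqref{term}, these replacements change $A_e\circ\psi_\Delta$ by a function of degree at most $e-N$ on $\Delta_0$. So they change \eqref{theta} by an element of degree at most $m-N\leq-B$. Each $Z_n$ occurring in $R$ has at most $E+1$ factors. We conclude that, up to an error of degree at most $-B$, the function $\Theta_m$ has complexity at most $L=(E+1)N$.

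Let $U$ be the set of clean cells $\Delta$ of level $I$ such that every outer point in $\Delta^+$ lies in a cell of level $I+N$. An outer point that lies in no such cell has $G_v>D^{-I-N}$. So the complement of $U$ has density at most $(D^7+D^N)\eps$. This is less than $D^{-L}$, because $\eps$ is small.

Let $(\omega_\Delta)_{\Delta\in U}$ be given by Lemma \ref{RM}. These weights are rational, so multiplying by them does not increase degrees. Combining the lemma with \eqref{total} and \eqref{local}, we get
$$\deg\Big(q_m-\sum_{\Delta\in U}\omega_\Delta\int_{\Delta^+}(f^I)^m\,d\nu_v\Big)\leq-B.$$
Push $\sum_{\Delta\in U}\omega_\Delta\,\nu_v|_{\Delta^+}$ forward by $f^I$. Then move each of its outer points to a point of $J_v$ in the same cell of level $N$. The result is a measure $\mu_v$ on $J_v$. By \eqref{osc}, the family $(\mu_v)$ lies in $\cM_B$, with approximate moments $q_0,\dots,q_B$.

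Lemma \ref{ML} now provides a charge without outer points, of order $m_0$ and with first non-zero moment $p_k$. We take $\nu'$ to be $D^{-I}$ times its pull-back by $f^I$.
\end{proof}

This completes the proof of Proposition \ref{cancel}, and hence of Theorem \ref{main}.

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{galois}]
Here $\Sigma=\{\infty\}$, and taking $s=t^e$ gives $g_\infty=g$. The space $W=W_\infty$ is a non-zero quotient of the standard representation of $S_D$ over $\Q$, which is irreducible. So $\dim W=D-1$, which is $(G1)$.

The set $L=\{c\in\C:cW\subset W\}$ is a number field of degree at most $D-1$. It lies in the splitting field of $g$ and is stable under $S_D$. The subgroup that fixes $L$ pointwise is normal of index at most $D-1$, so it contains $A_D$. Thus $L$ commutes with $A_D$ on $W$.

If $D\geq4$, then $A_D$ is doubly transitive and acts absolutely irreducibly on $W$. So $L=\Q$. If $D=3$ and $L\neq\Q$, then $W$ is a line over $L$, and a $3$-cycle acts on it as multiplication by a primitive cube root of unity. The roots of $g$ then form an equilateral triangle, so $g=(Y-a)^3-b$, which we have excluded. This proves $(G2)$.
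\end{proof}

\begin{proof}[Proof of Corollary \ref{factors}]
Each of the $D^n$ roots of $f^n(z)-\beta$ is non-preperiodic and has canonical height $D^{-n}\hat h_f(\beta)$. By Theorem \ref{main}, each irreducible factor has degree at least $c_fD^n/\hat h_f(\beta)$.
\end{proof}

\end{document}
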